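\documentclass{amsart}
\usepackage{parskip}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\SSS}{\mathbb{S}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{Contact homeomorphisms are rigid in codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary: 53D10; Secondary: 57R17}

\begin{abstract}
We prove a relative Eliashberg--Gromov theorem in contact geometry. A contact homeomorphism that restricts to a diffeomorphism between submanifolds of codimension at most two preserves the induced contact forms, up to a positive factor, on a dense open set. For contact submanifolds of codimension two we also obtain rigidity when the restriction is only continuous. Nothing is assumed about conformal factors. The main tool is the non-negative loop that rotates the normal disk.
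\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation}

Consider two co-oriented contact manifolds $(M,\xi=\ker\alpha)$ and $(M',\xi'=\ker\alpha')$ of dimension $2n+1\geq3$. We call a homeomorphism $h:M\to M'$ a \emph{contact homeomorphism} if, near every point, it is a uniform limit of contact embeddings that preserve the co-orientations. Smooth contact homeomorphisms are contactomorphisms, by work of S. M\"uller and P. Spaeth \cite{MS}. This is the contact form of the Eliashberg--Gromov theorem.

The relative problem asks what happens if $h$ is smooth only along a submanifold: must it still respect the structure induced there? In symplectic geometry this question is due to L. Buhovsky and E. Opshtein \cite{BO}. They answered it positively for coisotropic submanifolds, building on \cite{HLS}, and for symplectic submanifolds of codimension two. They answered it negatively for symplectic submanifolds of codimension at least four. These results do not transfer to contact manifolds. The lift of a contactomorphism to the symplectization involves its conformal factor, and uniform convergence gives no control of that factor.

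The known rigidity results for contact homeomorphisms concern coisotropic submanifolds. D. Rosen and J. Zhang \cite{RZ} and M. Usher \cite{Us} treated them under hypotheses on the conformal factors. These hypotheses were removed by G. Dimitroglou Rizell and M. Sullivan \cite{DRS} for properly embedded Legendrians, and by T. Asano, Y. Ike, C. Kuo and W. Li \cite{AIKL} for coisotropic submanifolds of cosphere bundles. B. Serraille and M. Stoki\'c \cite{SS} showed that characteristic foliations of surfaces in $3$--manifolds are preserved. In the opposite direction, Stoki\'c \cite{St1} constructed contact homeomorphisms in dimension at least five that take an isotropic curve to a transverse one. So contact submanifolds of codimension four are not rigid.

We know of no corresponding result for contact submanifolds of codimension two, and they look flexible. They are nowhere coisotropic, and they satisfy an existence $h$--principle \cite{CPP}. Moreover, D. Pancholi, J. L. P\'erez and F. Presas \cite{PPP} observed that rotating the normal disk is a non-negative loop of contactomorphisms, and deduced that every closed Legendrian in a neighborhood $N\times\mathbb{D}^2$ lies on a positive loop. The goal of this note is to show that this same loop makes such submanifolds rigid, and thereby to solve the relative problem in codimension at most two.

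\subsection{Statement of the results}

Throughout, $h:M\to M'$ is a contact homeomorphism. Submanifolds are smooth and embedded, and need not be closed. A contact submanifold $N$ of codimension two is oriented by $\alpha\wedge d\alpha^{n-1}$. Our key result is the following.

\begin{theorem}\label{thm:key}
Suppose that $h(N)=N'$, where $N$ and $N'$ are contact submanifolds of codimension two.
\begin{enumerate}
\item[(a)] The homeomorphism $h|_N$ preserves orientations.
\item[(b)] Let $\Lambda$ be a Legendrian submanifold of $N$. Every point of $h(\Lambda)$ has a neighborhood $V'$ in $N'$ with the following property. If $f\in C^\infty_c(V')$ vanishes on $h(\Lambda)$, then the contact flow of $f$ on $N'$ preserves $h(\Lambda)$.
\item[(c)] If $h|_N$ is a diffeomorphism, then it is a contactomorphism preserving the co-orientations.
\end{enumerate}
\end{theorem}

In (b), the set $h(\Lambda)$ need not be smooth. The idea of the proof is that the rotation about $N$ stops being a loop on the universal cover of the complement of $N$. Locally this cover is an open subset of a $1$--jet space, where generating functions apply. A Legendrian can wind about $N$ as many times as we like with arbitrarily small total action. The middle of such a helix then records what happens on $N$.

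The main consequence is the relative Eliashberg--Gromov theorem.

\begin{theorem}\label{thm:main}
Let $S\subset M$ be a submanifold of codimension at most two. Assume that $h$ restricts to a diffeomorphism $\varphi$ from $S$ onto a submanifold $S'$. Then, on a dense open subset of $S$,
\[\varphi^*(\alpha'|_{S'})=g\cdot\alpha|_S\]
for a positive function $g$.
\end{theorem}

Let us now drop the smoothness of the restriction. A coisotropic submanifold is called \emph{regular} if it is transverse to the contact structure.

\begin{theorem}\label{thm:continuous}
Let $N\subset M$ be a contact submanifold of codimension two, and assume that $N'=h(N)$ is a submanifold. Give $N'$ the orientation induced by $h$.
\begin{enumerate}
\item[(a)] The form $\alpha'\wedge(d\alpha')^{n-1}$ is non-negative on $N'$, and positive on a dense open subset.
\item[(b)] Assume that $N'$ is contact. If $C$ is coisotropic in $N$ and $C'=h(C)$ is a submanifold, then $C'$ is coisotropic in $N'$. If both are regular, then $h$ takes the characteristic leaves of $C$ onto those of $C'$.
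\end{enumerate}
\end{theorem}

The example of \cite{St1} shows that the density in (a) fails in codimension four. We state two particular cases.

\begin{corollary}\label{cor:transverse}
In dimension three, no contact homeomorphism takes a positively transverse arc onto a negatively transverse one, with their orientations.
\end{corollary}

\begin{corollary}\label{cor:tori}
In $(\SSS^1\times\R^4,\ dt+r_1^2d\theta_1+r_2^2d\theta_2)$ put $N=\{r_2=0\}$ and $T_a=\{r_1\leq a,\ r_2=0\}$. Let $h:M\to M'$ be a contact homeomorphism between open subsets, with $T_a\subset M$, $h(M\cap N)=M'\cap N$ and $h(T_a)=T_b$. If $h$ preserves the homology classes of the two coordinate circles of the boundary torus, then $a=b$.
\end{corollary}

Serraille and Stoki\'c ask whether a contact homeomorphism can reverse the orientation of a characteristic foliation \cite[Question 1]{SS}. Our preliminaries give a negative answer, once co-orientations are respected as above.

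\begin{proposition}\label{prop:surfaces}
Let $n=1$. Suppose that $h$ takes an oriented surface $\Sigma$ onto an oriented surface $\Sigma'$, preserving orientations, and takes non-singular characteristic leaves to non-singular characteristic leaves. Then it preserves the orientation of these leaves.
\end{proposition}

In the setting of \cite{SS}, the assumption on leaves always holds, by Theorem 1 of that paper.

We do not prove that $h|_N$ is itself a limit of contactomorphisms, and we do not treat codimension three.

\subsection{Acknowledgements}

The rotation, together with the remark that it moves every Legendrian, is taken from \cite{PPP}. Positive loops were first used to prove $C^0$--rigidity in \cite{DRS}, and Lemma \ref{lem:legendrian} is a local variant of that argument. Lemma \ref{lem:height} is the monotonicity principle of \cite{CFP,CN}. Covers around a contact submanifold of codimension two were used in \cite{NP} to study the size of its neighborhoods. Flows of functions vanishing on a set are used to detect coisotropy in \cite{HLS,Us}.

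\section{Preliminaries}

\subsection{Hamiltonians and submanifolds}

Let $R$ be the Reeb field of $\alpha$. The contact vector field $X_F$ of a function $F$ is defined by $\alpha(X_F)=F$ and $i_{X_F}d\alpha=dF(R)\alpha-dF$. Its flow $\Phi_t$ satisfies
\begin{equation}\label{eq:flow}
\Phi_t^*\alpha=e^{\kappa_t}\alpha,\qquad F\circ\Phi_t=e^{\kappa_t}F,\qquad \kappa_t=\int_0^t dF(R)\circ\Phi_s\,ds.
\end{equation}
The \emph{speed} of a path is the value of $\alpha$ on its velocity. An isotopy is \emph{non-negative} if all its points have non-negative speed.

We use the form $dz-y\,dx$ on $J^1\R^m$. We write $O$ for the zero section and $j^1u$ for the $1$--jet graph of a function $u$. A point $(q,y,z)$ is said to lie \emph{over} $q$ and to have \emph{height} $z$.

A submanifold $Z$ is \emph{coisotropic} at $p$ if $T_pZ\cap\xi_p$ contains its $d\alpha$--orthogonal in $\xi_p$. The definition of $X_F$ gives
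\begin{equation}\label{eq:perp}
(T_pZ\cap\xi_p)^\perp=\{X_F(p):F|_Z=0\}.
\end{equation}
We will use the following standard facts.

\begin{enumerate}
\item[(F1)] If $Z$ is not coisotropic at $p$, then near $p$ it lies in a contact submanifold of codimension two. Indeed, by \eqref{eq:perp} there are $F,G$ vanishing on $Z$ with $d\alpha(X_F,X_G)\neq0$ at $p$, and we take $\{F=G=0\}$. Hence being coisotropic is a closed condition on $p$. Also, a submanifold of codimension two is, at each point, either contact or coisotropic.
\item[(F2)] A regular coisotropic submanifold of codimension $k$ is locally $\{y_1=\dots=y_k=0\}\subset J^1\R^n$, by the relative Darboux theorem \cite{AG}. Its characteristic leaves, which are tangent to \eqref{eq:perp}, are spanned by $\partial_{x_1},\dots,\partial_{x_k}$. Each of its tangent vectors lying in $\xi$ is tangent to a Legendrian disk contained in it.
\item[(F3)] A coisotropic submanifold is Legendrian if it has dimension $n$, or if it is everywhere tangent to $\xi$. Together with (F2), this shows that every coisotropic submanifold contains Legendrian disks through a dense set of points.
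\end{enumerate}

\subsection{The rotation}

Consider $P=J^1\R^{n-1}\times\R^2$ with its Euclidean distance. Write $w=(x,y,z)$ for the first factor, and $(r,\theta)$ for polar coordinates on the second. Put
\[\rho=r^2,\qquad \alpha=dz-y\,dx+\rho\,d\theta,\qquad N_0=\{\rho=0\}.\]
A contact submanifold of codimension two, together with a Legendrian submanifold of it, is locally modelled on $(P,N_0,O)$, where $O$ is the zero section of $N_0$. This follows from the neighborhood theorems \cite[Section 2.5]{Ge}. The flow of a Hamiltonian $F(w,\rho,\theta)$ is given by
\begin{equation}\label{eq:model}
\dot w=X_{F(\cdot,\rho,\theta)}-\rho F_\rho\,\partial_z,\qquad \dot\rho=\rho F_z-F_\theta,\qquad \dot\theta=F_\rho .
\end{equation}
In particular, a smooth function of $(w,\rho)$ generates a flow that preserves $N_0$ and restricts on it to the flow of $F|_{N_0}$. The Hamiltonian $\rho$ generates the rotation $\partial_\theta$.

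\begin{definition}
Let $\Omega\subset P$ be an open ball centered at $0$. A \emph{cut-off rotation} on $\Omega$ is the flow $\Psi_t$ of $\chi\rho$, where $\chi\geq0$ is compactly supported and equals $1$ on $\Omega$.
\end{definition}

This flow is non-negative and fixes $N_0$ pointwise. On $\Omega$ it is the rotation of angle $t$, so $\Psi_{2\pi}$ is the identity there.

\subsection{Conjugation}

Let $h:U\to U'$ be a homeomorphism between open subsets of $J^1\R^n$ or of $P$. Assume that it is the limit, uniformly on compact sets, of contact embeddings $h_k$ of $U$ that preserve the co-orientations. Let $\Phi_\tau$ be a smooth family of contactomorphisms supported in a compact subset of $U'$. Here $\tau$ ranges over a compact interval or rectangle, and $\Phi_0=Id$. We put
\[\Phi^k_\tau=h_k^{-1}\circ\Phi_\tau\circ h_k,\qquad \bar\Phi_\tau=h^{-1}\circ\Phi_\tau\circ h,\]
and extend these maps by the identity.

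\begin{lemma}\label{lem:conj}
For large $k$, the maps $\Phi^k_\tau$ are well-defined contactomorphisms supported in a fixed compact subset of $U$. They converge to $\bar\Phi_\tau$, uniformly in the point and in $\tau$. Moreover, $h^{-1}$ is a contact homeomorphism.
\end{lemma}

\begin{proof}
Given a compact set $K'\subset U'$, choose a compact set $K\subset U$ whose interior contains $h^{-1}(K')$. For large $k$, the distance from $h_k$ to $h$ on $K$ is less than $\dist(K',h(\partial K))$. Then $h_k|_K$ has the same degree $\pm1$ as $h|_K$ over every point of $K'$, so $K'\subset h_k(K)$. If $h_k(a)=a'\in K'$, then $a\in K$ and $h(a)$ is uniformly close to $a'$. Thus $h_k^{-1}\to h^{-1}$ uniformly on $K'$. All the claims follow.
\end{proof}

The degree argument also shows that $h$ preserves the orientations given by $\alpha\wedge d\alpha^n$. Note that conjugation by $h_k$ preserves the sign of the speed of a path, although not its size.

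\subsection{Heights of Legendrians}

A Legendrian in $J^1\R^n$ is \emph{admissible} if it is obtained from a graph $j^1u$ by a compactly supported Legendrian isotopy. We write $L_0\preceq L_1$ if $L_0$ and $L_1$ are joined by a compactly supported non-negative Legendrian isotopy. This relation is transitive.

\begin{lemma}[cf. \cite{CFP,CN}]\label{lem:height}
Let $L_0\preceq L_1$ be admissible, and let $q\in\R^n$. Then there are points of $L_0$ and $L_1$ over $q$ whose heights satisfy $z_0\leq z_1$.
\end{lemma}

\begin{proof}
Subtracting $j^1u$, we may assume that $u=0$. Since the isotopies have compact support, we may also replace $\R^n$ by $\SSS^n$. Let $L_t$ be the non-negative isotopy.

Chekanov's theorem \cite{Ch} states that a Legendrian isotopy of the zero section over a closed manifold has a smooth family of generating functions quadratic at infinity. Thus there are functions $S_t:\SSS^n\times\R^d\to\R$, equal outside a compact set to a fixed non-degenerate quadratic form in $\zeta\in\R^d$, such that $\partial_\zeta S_t$ vanishes transversely and
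\[L_t=\{(x,\partial_xS_t,S_t):\partial_\zeta S_t=0\}.\]
Where $\partial_\zeta S_t=0$, the derivative $\partial_tS_t$ is the speed of $L_t$, so it is non-negative.

Put $s_t=S_t(q,\cdot)$, and let $z_t$ be the min-max value of $s_t$ for the generator of the homology of $(\R^d,\{s_t\ll0\})$. It is a critical value, and hence the height of a point of $L_t$ over $q$.

Fix $\varepsilon>0$. By compactness, $\partial_ts_t+\lambda|\nabla s_t|^2\geq-\varepsilon$ for a large constant $\lambda$. The inequality persists if we cut $\lambda$ off outside a compact set containing the supports of all $\partial_ts_t$. The flow $\Gamma_t$ of $\lambda\nabla s_t$ is then compactly supported, and $s_1\circ\Gamma_1\geq s_0-\varepsilon$. Therefore $z_1\geq z_0-\varepsilon$.
\end{proof}

\begin{remark}\label{rem:limit}
The conclusion passes to limits. Suppose that $L_0^k\preceq L_1^k$ are the images of a fixed graph under maps which are the identity outside a fixed compact set and converge uniformly. The points given by Lemma \ref{lem:height} then stay bounded. Hence the limit sets also have points over $q$ with $z_0\leq z_1$.
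\end{remark}

\section{Proof of Theorem \ref{thm:key}}

The statement is local. Using the model $P$ on both sides and rescaling, we assume that $h$ is as in Lemma \ref{lem:conj}, with
\[U=\{|w|<1,\ r<1\},\qquad h(0)=0,\qquad h(U\cap N_0)=U'\cap N_0 .\]
The given Legendrian, when there is one, is $O\cap U$.

The universal cover of $P\setminus N_0$ is $\widetilde P=\{(w,\rho,\theta):\rho>0,\ \theta\in\R\}$. It is an open subset of $J^1\R^n$, with base coordinates $(x,\theta)$, momenta $(y,-\rho)$ and height $z$.

\begin{definition}
Let $0<\delta<1$ and $\ell>0$. A \emph{$(\delta,\ell)$--helix} is a Legendrian
\[H=j^1(-v)=\{y=0,\ z=-v(\theta),\ \rho=v'(\theta)\}\subset\widetilde P,\]
where $v$ is an odd function with $v'>0$ such that, for some $\ell'>\ell$,
\[v'\leq\delta^2\text{ on }[-\ell,\ell],\qquad |v|\leq\delta\text{ on }[-\ell',\ell'],\qquad v'\geq1\text{ outside }(-\ell',\ell').\]
\end{definition}

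Helices exist for all $\delta$ and $\ell$: take $v'$ very small on $[-\ell,\ell]$, and let it increase to $1$ on $[\ell,\ell+\delta/2]$. A helix projects injectively to $P$, because $z$ is strictly monotone in $\theta$. Its points with $r<1$ satisfy $y=0$ and $|z|\leq\delta$. Its part above any compact subset of $U$ is compact.

Let $\Phi_\tau$ be a family as in Lemma \ref{lem:conj} that preserves $N_0$. Then $\bar\Phi_\tau$ preserves $N_0$ too, so it lifts to a family of homeomorphisms of $\widetilde P$ starting at the identity. Denote by $H_\tau$ the image of $H$ under this lift.

The maps $\Phi^k_\tau$ need not preserve $N_0$. However, for a fixed helix and large $k$, they keep its projection away from $N_0$, by compactness. The resulting family of Legendrian embeddings therefore lifts to $\widetilde P$. We obtain admissible Legendrians $H^k_\tau\subset J^1\R^n$, converging to $H_\tau$ as in Remark \ref{rem:limit}.

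The next lemma says that the middle of a long, thin helix follows the motion of $N_0$.

\begin{lemma}\label{lem:helix}
Let $\Phi_t$, $t\in[0,T]$, be an isotopy as above, and let $\varepsilon>0$. There are $\delta_0$ and $\ell_0$ such that the following holds for every $(\delta,\ell)$--helix with $\delta\leq\delta_0$ and $\ell\geq\ell_0$. If $a\in H$ is taken to a point $a_T\in H_T$ with $|\theta|\leq2$, then there is $a_0\in O$ such that, after projecting to $P$,
\[|a-a_0|\leq\varepsilon,\qquad |a_T-\bar\Phi_T(a_0)|\leq\varepsilon .\]
\end{lemma}

\begin{proof}
Choose $\delta_0<\min(1,\varepsilon/2)$ so that $\bar\Phi_T$ takes points at distance at most $2\delta_0$ to points at distance at most $\varepsilon$. The change of $\theta$ under the lift of $\bar\Phi_T$ is a continuous function on $P\setminus N_0$ that vanishes outside a bounded set. On $\{r\geq\delta_0\}$ its absolute value is thus bounded by some $\Theta$. Put $\ell_0=\Theta+3$.

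A point of $H$ with $r>\delta_0$ has $|\theta|>\ell_0$, so its image has $|\theta|>2$. Hence $a$ satisfies $r\leq\delta_0$, $y=0$ and $|z|\leq\delta_0$. We take for $a_0$ the point of $O$ with the same coordinate $x$.
\end{proof}

\subsection{Proof of (a)}

Let $\Psi_t$, $t\in[0,2\pi]$, be a cut-off rotation on a ball $\Omega$, supported in $U'$. For $a\in h^{-1}(\Omega)\setminus N_0$, the loop $\bar\Psi_t(a)$ is the preimage under $h$ of a positive meridian of $N_0$. Its winding number about $N_0$ is a sign $\nu=\pm1$ that does not depend on $a$. The map $h$ preserves the orientation of $P$, and local linking numbers are topological invariants. So $\nu=1$ if and only if $h|_{N_0}$ preserves orientations.

Choose $\varepsilon$ so that the closed ball of radius $2\varepsilon$ about $0$ lies in $h^{-1}(\Omega)$. Take a helix given by Lemma \ref{lem:helix} for $\Psi_t$ and $\varepsilon$.

Consider a point of $H_{2\pi}$ over $(x,\theta)=(0,0)$, coming from $a\in H$. Since $\bar\Psi_{2\pi}$ fixes $O$ pointwise, the point $a_0$ of the lemma satisfies $|a_0|\leq\varepsilon$. Hence $a$ projects into $h^{-1}(\Omega)$. Above this set, the lift of $\bar\Psi_{2\pi}$ is the deck transformation $\theta\mapsto\theta+2\pi\nu$. It follows that $a$ has $\theta=-2\pi\nu$, and that our point has height
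\[-v(-2\pi\nu)=\nu\,v(2\pi).\]
The only point of $H$ over $(0,0)$ has height $0$. The rotation is non-negative, so $H\preceq H^k_{2\pi}$. Remark \ref{rem:limit} gives $\nu\,v(2\pi)\geq0$, and thus $\nu=1$. \qed

\subsection{Proof of (b)}

Put $V'=U'\cap N_0$, and let $f\in C^\infty_c(V')$ vanish on $h(O\cap U)$. Let $\phi$ be the time-one map of its flow on $N_0$. Put $\bar\phi=h^{-1}\circ\phi\circ h$, extended to $N_0$ by the identity. It suffices to prove that $O\subset\bar\phi(O)$, since we may then replace $f$ by any positive or negative multiple.

Assume that some $p=(q,0,0)\in O$ does not lie in $\bar\phi(O)$. Choose a closed ball $B\subset N_0$ centered at $p$ and disjoint from $\bar\phi(O)$. We make the remaining choices in the following order.

\textbf{Step 1: a test flow.} Let $b$ be a function on $N_0$, supported in $B$ and positive at $p$, and let $G_s$ be its flow. If $b$ is $C^\infty$--small, then $G_1(O)$ is a graph whose height over $q$ is a positive number $2c$. By compactness there is $\gamma\in(0,c)$ such that
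\begin{equation}\label{eq:test}
\dist(w,O)\leq\gamma\ \text{ and }\ x(G_1(w))=q\quad\Longrightarrow\quad z(G_1(w))>c .
\end{equation}
Choose $\beta(\theta)$ supported in $(-1,1)$ with $\beta(0)=1$. Let $\widehat G$ be the time-one map of $b(w)\beta(\theta)$ on the whole of $J^1\R^n$, where $\rho$ may have any sign. By \eqref{eq:model}, this flow is complete, and $\widehat G$ preserves $\theta$ and acts on $w$ as $G_{\beta(\theta)}$. It is supported in
\[W=\{w\in B,\ |\theta|\leq1\}.\]
An admissible Legendrian meets $W$ in a compact set. Hence $\widehat G$ preserves admissibility and the relation $\preceq$.

\textbf{Step 2: a small positive push.} Choose $\rho_1>0$ with $K=\supp f\times\{\rho\leq\rho_1\}$ contained in $U'$. Take $\rho_1$ small enough that there is a function $e(w,\rho)\geq0$, compactly supported in $U'$, which equals $1$ near $K$. Its flow $E_s$ preserves $N_0$. Fix $\sigma>0$ so that, for $|s|\leq\sigma$,
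\begin{itemize}
\item $E_s(K)$ lies in the interior of $\{e=1\}$;
\item $\bar E_s$ moves every point by less than $\gamma/2$.
\end{itemize}

\textbf{Step 3: extending the flow of $f$.} Put $A=\exp(\max|f_z|)$ and $Y=(O\times\R^2)\cap U$. The compact set $h(Y)\cap K$ meets $N_0$ only inside $h(O\cap U)$, where $f$ vanishes. So there is a cut-off function $\chi(\rho)\in[0,1]$, equal to $1$ near $0$ and supported in $[0,\rho_1]$, such that $F=f\chi$ satisfies $|F|\leq\sigma/3A$ on $h(Y)$.

By uniform continuity, there is $\delta_1>0$ such that $|F\circ h|\leq2\sigma/3A$ at all points of $U$ with $y=0$ and $|z|\leq\delta_1$. The flow $\Phi_t$ of $F$ preserves $N_0$, and $\bar\Phi_1$ restricts to $\bar\phi$ on it. By \eqref{eq:flow}, we have $|F\circ\Phi_t|\leq A|F|$ for $t\in[0,1]$.

\textbf{Step 4: the helix.} Apply Lemma \ref{lem:helix} to $\Phi_t$, $t\in[0,1]$, with $\varepsilon=\frac12\dist(B,\bar\phi(O))$. Fix a helix $H$ as given there, with $\delta\leq\min(\delta_1,\gamma/2)$. Consider the family
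\[E_s\circ\Phi_t,\qquad (s,t)\in[-\sigma,\sigma]\times[0,1],\]
and the associated Legendrians $H^k_{s,t}$. From now on $k$ is large.

We claim that
\begin{equation}\label{eq:sandwich}
H^k_{-\sigma,0}\preceq H^k_{0,1}\preceq H^k_{\sigma,0}.
\end{equation}
Let $a'$ be the image under $h_k$ of a point of $U$ on the projection of $H$. By Step 3, $|F(a')|\leq\sigma/A$, and so $|F(\Phi_t(a'))|\leq\sigma$. Follow the segments from $(-\sigma,0)$ to $(0,1)$ and from $(0,1)$ to $(\sigma,0)$, with $\dot s=\sigma$ and $\dot t=\pm1$. The speed of $E_s(\Phi_t(a'))$ is
\[\sigma\,e(E_s(\Phi_t(a')))\pm\lambda\,F(\Phi_t(a')),\]
where $E_s^*\alpha=\lambda\alpha$ at $\Phi_t(a')$. If $F(\Phi_t(a'))=0$, this is non-negative. Otherwise $\Phi_t(a')\in K$, so $e=\lambda=1$ in this formula by Step 2, and the speed is again non-negative. Conjugating by $h_k$ and lifting to $\widetilde P$ proves \eqref{eq:sandwich}.

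By Lemma \ref{lem:helix}, the points of $H_{0,1}$ with $|\theta|\leq2$ have $\dist(w,B)\geq\varepsilon$. Hence $H^k_{0,1}$ misses $W$, and it is fixed by $\widehat G$. Applying $\widehat G$ to the first relation in \eqref{eq:sandwich}, we get
\begin{equation}\label{eq:final}
\widehat G(H^k_{-\sigma,0})\preceq H^k_{0,1}\preceq H^k_{\sigma,0}.
\end{equation}

Now take a point of $H^k_{\pm\sigma,0}$ with $\theta=0$. It comes from a point of $H$ that either projects into $U$ or has not moved. In both cases that point has $r<1$, and hence $y=0$ and $|z|\leq\gamma/2$. By Step 2, our point satisfies $\dist(w,O)\leq\gamma$.

Therefore, over $(q,0)$, all the heights of $H^k_{\sigma,0}$ are at most $\gamma<c$. By \eqref{eq:test}, all the heights of $\widehat G(H^k_{-\sigma,0})$ over $(q,0)$ exceed $c$. Together with \eqref{eq:final}, this contradicts Lemma \ref{lem:height}. \qed

\subsection{Proof of (c)}

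Let $\Lambda$ be a Legendrian disk in $N$. Its image is now a submanifold of the same dimension. By (b) and \eqref{eq:perp} this image is coisotropic in $N'$, and so it is Legendrian by (F3). Every vector of $\xi\cap TN$ is tangent to such a disk. Hence $h|_N$ is a contactomorphism.

Assume that it reverses the co-orientation at $0$. Let $F(w,\rho)\geq0$ be compactly supported in $U'$ and positive at $0$, with flow $\Phi_t$. The restriction of $\bar\Phi_t$ to $N_0$ is a smooth contact flow whose Hamiltonian is negative at $0$. For small $T>0$, the Legendrian $\bar\Phi_T(O)$ is thus a graph with negative height over $x=0$.

Choose $\varepsilon$ so that every point of $P$ with $x=0$ and within distance $\varepsilon$ of this graph has negative height. For a helix given by Lemma \ref{lem:helix}, all the heights of $H_T$ over $(0,0)$ are negative. But $H\preceq H^k_T$, and $H$ has height $0$ over $(0,0)$. This contradicts Remark \ref{rem:limit}. \qed

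\section{Proof of Theorem \ref{thm:main}}

We first need to separate contact submanifolds from coisotropic ones. This follows from the rotation, without any helix.

\begin{lemma}\label{lem:legendrian}
A contact homeomorphism cannot take a Legendrian disk of $M$ into a contact submanifold of codimension two.
\end{lemma}

\begin{proof}
Otherwise, there are charts $U\subset J^1\R^n$ and $U'\subset P$ with $h(0)=0$ and $h(O\cap U)\subset N_0$. Let $\Psi_t$, $t\in[0,2\pi]$, be a cut-off rotation on a ball $\Omega$, supported in $U'$. Then $\bar\Psi_t$ fixes $O$ pointwise.

Choose $\varepsilon$ so that $h$ maps the closed ball $D$ of radius $2\varepsilon$ about $0$ into $\Omega$. Fix $k$ so large that $h_k(D)\subset\Omega$ and that all the maps $\Psi^k_t$ move the points of $O$ by at most $\varepsilon$. Put $L_t=\Psi^k_t(O)$. This is a non-negative isotopy.

An isotropic submanifold of $N_0$ has dimension at most $n-1$. So there is $q\in O$ with $|q|<\varepsilon$ and $h_k(q)\notin N_0$, and the speed of $q$ at $t=0$ is positive. For small $\tau>0$, the Legendrian $L_\tau$ is then a graph with positive height over $q$.

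On the other hand, a point of $L_{2\pi}$ over $q$ comes from a point of $O\cap D$, and $\Psi^k_{2\pi}$ is the identity on $D$. So it has height $0$. Since $L_\tau\preceq L_{2\pi}$, this contradicts Lemma \ref{lem:height}.
\end{proof}

By (F1) and (F3), it follows that the image of a Legendrian disk is Legendrian whenever it is a submanifold. In cosphere bundles this is contained in \cite{AIKL}. As is pointed out there, it is incompatible with the example announced in \cite{St2}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Open sets and hypersurfaces are coisotropic. So, by (F1) and (F3), there is a dense open subset of $S$ near whose points each of $S$ and $S'$ has one of three types: contact of codimension two, Legendrian, or regular coisotropic. The two types agree. Indeed, Lemma \ref{lem:legendrian}, applied to $h$ and to $h^{-1}$, separates the first type from the others, and these two have different dimensions.

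For the first type, the claim is Theorem \ref{thm:key}(c). For the second, both forms vanish.

Assume now that $S$ and $S'$ are regular coisotropic. The map $\varphi$ takes Legendrian disks in $S$ to Legendrian disks. By (F2), we get $\varphi^*\alpha'=g\alpha$ on $S$, and $g\neq0$ because $S'$ is regular. It remains to determine the sign of $g$.

Use the model of (F2) on both sides, with $h(0)=0$. Then $O\subset S$, and $\partial_z$ is tangent to $S'$. Let $F\geq0$ be compactly supported in the target chart and equal to $1$ near $0$, with flow $\Phi_t$. For small $t>0$, the map $\bar\Phi_t$ is uniformly close to the identity. So the points of $\bar\Phi_t(O)$ over $x=0$ come from a small neighborhood $D$ of $0$ in $O$. On it we have
\[\bar\Phi_t(D)=\varphi^{-1}\big(\varphi(D)+t\,\partial_z\big).\]
This is a smooth Legendrian isotopy whose speed has the sign of $g$. Hence, for small $t>0$, the set $\bar\Phi_t(O)$ has a single point over $x=0$, and its height is non-zero with the sign of $g$. Since $O\preceq\Phi^k_t(O)$, Remark \ref{rem:limit} gives $g>0$.
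\end{proof}

\section{Proof of Theorem \ref{thm:continuous} and Corollaries}

\begin{proof}[Proof of Theorem \ref{thm:continuous}]
(a) Suppose that $N'$ is nowhere contact on some open subset. By (F1) and (F3), this subset contains a Legendrian disk of $M'$. The map $h^{-1}$ takes the disk into $N$, which contradicts Lemma \ref{lem:legendrian}. So $N'$ is contact on a dense open subset. On it, $\alpha'\wedge(d\alpha')^{n-1}$ is positive by Theorem \ref{thm:key}(a). Non-negativity on all of $N'$ follows by continuity.

(b) Let $p$ lie on a Legendrian disk $\Lambda$ of $N$ contained in $C$. Let $f$ be a function on $N'$, supported near $h(p)$, that vanishes on $C'$. By Theorem \ref{thm:key}(b), the orbit of $h(p)$ under the flow of $f$ stays in $h(\Lambda)\subset C'$. By \eqref{eq:perp}, $C'$ is coisotropic at $h(p)$. Such points are dense by (F3), so $C'$ is coisotropic by (F1).

Assume that $C$ and $C'$ are regular. In the model of (F2) for $C\subset N$, centered at an arbitrary point $p$, the local leaf through $p$ is the intersection of two Legendrian disks contained in $C$:
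\[\{y=0,\ z=0\}\qquad\text{and}\qquad\{y_1=\dots=y_k=0,\ x_{k+1}=\dots=x_{n-1}=0,\ z=0\}.\]
The flows of the functions $f$ above preserve the images of both disks. By \eqref{eq:perp}, their orbits through $h(p)$ fill a neighborhood of $h(p)$ in its leaf. Hence $h^{-1}$ takes this neighborhood into the leaf of $p$. The same argument applies with $h$ and $h^{-1}$ exchanged. Since leaves are connected, they correspond.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:transverse}]
Transverse arcs in a contact $3$--manifold are contact submanifolds of codimension two, oriented by the contact form. Apply Theorem \ref{thm:key}(a).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:tori}]
The torus $\partial T_a$ is regular coisotropic in $N$, and its leaves are the lines $dt=-a^2d\theta_1$. By Theorem \ref{thm:continuous}(b), $h$ takes them to the lines $dt=-b^2d\theta_1$ of $\partial T_b$. The assumption on homology implies that the induced map of universal covers is at bounded distance from the identity. So the two slopes agree.
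\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:surfaces}]
By (F2), we may assume that both surfaces are $\{y=0\}$ in $J^1\R$, and that $h(0)=0$. Near the origin we then have
\[h(x,0,z)=(a(x,z),0,b(z)),\]
with $b$ strictly monotone. The orientation of the leaves is determined by that of the surface and by their co-orientation $dz$. Hence it suffices to show that $b$ is increasing.

Let $F\geq0$ be compactly supported in the target chart and equal to $1$ near $0$, with flow $\Phi_t$. For small $t>0$, the points of $\bar\Phi_t(O)$ over $x=0$ come from points of $O$ near the origin. There $\Phi_t$ is the translation by $t\,\partial_z$, so they all have height $b^{-1}(t)$. Since $O\preceq\Phi^k_t(O)$, Remark \ref{rem:limit} gives $b^{-1}(t)\geq0$, as required.
\end{proof}

\end{document}
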